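\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmm}{Theorem}
\newtheorem*{corr}{Corollary}
\newtheorem*{conjj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Torsion at every prime for chessboard complexes and determinantal ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

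\begin{abstract}
We show that every prime occurs as torsion in the homology of a chessboard complex. It follows that there is no positive characteristic in which the ideals of $2\times2$ minors of generic matrices all have the same Betti numbers as in characteristic zero. For matching complexes, we prove Jonsson's conjecture on the existence and location of $p$-torsion for every odd prime $p$. We also show that any finite abelian group of odd order is a direct summand of the homology of all sufficiently large matching complexes and square chessboard complexes. The proofs combine the modular representation theory of symmetric groups with an analysis of the Laplacian over an integral group ring, adapted from work of Borcherds and Carnahan-Urano on the Monster Lie algebra.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The matching complex $M_n$ is the simplicial complex whose faces are the sets of pairwise disjoint edges in the complete graph $K_n$. The chessboard complex $M_{m,n}$ is defined in the same way from the complete bipartite graph $K_{m,n}$. The rational homology of both families is known, but it has been an open problem to say which primes occur as torsion in the integral homology. In this paper, we solve the problem for chessboard complexes, and we solve it at all odd primes for matching complexes.

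\subsection{Short history}

In 1978, Lascoux \cite{L78} found the minimal free resolutions of generic determinantal ideals in characteristic zero. Hashimoto \cite{H90} showed that they do not always have minimal integral forms: the $2\times2$ minors of a $5\times5$ matrix acquire an extra syzygy in characteristic 3. Andersen \cite{A92} found a similar example for symmetric matrices in characteristic 5. As explained by Reiner and Roberts \cite{RR00}, the multilinear syzygies of these two kinds of ideals are the homology groups of chessboard and matching complexes.

The complexes were also studied for their own sake. Bouc \cite{B92} computed the rational homology of $M_n$, and found that $\tilde H_1(M_7)\cong\bZ/3\bZ$. Connectivity bounds were proved in \cite{BLVZ94}, and the spectra of the Laplacians were determined by Friedman and Hanlon \cite{FH98} and by Dong and Wachs \cite{DW02}. Shareshian and Wachs \cite{SW07} found 3-torsion in the bottom homology of both families, and Jonsson \cite{J10b} found it in many other degrees for chessboard complexes. As far as we know, 3 is the only torsion prime that has been found for these.

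For matching complexes, Jonsson found 5-torsion in $\tilde H_4(M_{14})$ \cite{J09}. He then used a computer to find torsion of orders 7, 11 and 13 for $M_{23}$, $M_{47}$ and $M_{62}$, and conjectured that the pattern continues \cite{J10a}. For prime orders, the statement is the following:

\begin{conjj} (Jonsson)
If $p=2r+1$ is prime, then $\tilde H_{r(r+3)/2-1}(M_{r^2+4r+2})$ contains an element of order $p$.
\end{conjj}

\subsection{Motivation for the method}

Carnahan and Urano \cite{CU21}, following Borcherds \cite{B98}, treat the Chevalley-Eilenberg complex attached to the Monster Lie algebra as a complex of lattices over a group ring. Its Laplacian is an explicit integer on each graded piece, and wherever that integer is a unit at the relevant primes, the piece cancels. Evaluating functions on the representation ring then gives information about lattices whose structure is unknown.

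The same approach is available here. Our Laplacians are central elements of the group ring, and blocks play the role of graded pieces. At the prime 2, we use the cancellation exactly as they do, and it lets us carry an extension between two simple modules through a sequence of chessboards. At odd primes, we look at pieces where the Laplacian is not a unit, and we evaluate the multiplicity of one simple module. A Laplacian has no negative eigenvalues, so a good choice of simple module leaves only two terms in the complex. Self-duality then shows that the length of the torsion is half the valuation of the determinant of the Laplacian. The idea of shrinking the complex by means of the group action is already in \cite{J10a}, where subgroups are used in place of our primitive idempotents.

\subsection{Main results}

Homology has integer coefficients unless we say otherwise. Our first result proves the conjecture above.

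\begin{thmm} \textbf{\ref{thm:jonsson}:}
For every odd prime $p=2r+1$, the group $\tilde H_{r(r+3)/2-1}(M_{r^2+4r+2})$ has a direct summand $\bZ/p\bZ$.
\end{thmm}

For chessboard complexes, we obtain all primes.

\begin{thmm} \textbf{\ref{thm:chess-odd}, \ref{thm:two}:}
Let $p=a+b+1$ be prime, with $a,b\geq1$, and let $N=(a+1)(b+1)$. Then $\tilde H_{N-2}(M_{N+b,N+a})$ has a direct summand $\bZ/p\bZ$. Furthermore, $M_{10,9}$ and $M_{14,14}$ have 2-torsion in their homology.
\end{thmm}

Hashimoto's example is the case $a=b=1$. The square boards give the following extension of his theorem.

\begin{corr} \textbf{\ref{cor:betti}:}
For every prime $p$, the ideal of $2\times2$ minors of a sufficiently large generic square matrix has different Betti numbers in characteristics $0$ and $p$.
\end{corr}

Finally, the odd torsion satisfies no restriction at all.

\begin{thmm} \textbf{\ref{thm:main}:}
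Let $T$ be a finite abelian group of odd order. For all sufficiently large $n$, both $\bigoplus_i\tilde H_i(M_n)$ and $\bigoplus_i\tilde H_i(M_{n,n})$ have a direct summand isomorphic to $T$.
\end{thmm}

None of the proofs uses a computer. We do not decide whether matching complexes have 2-torsion, and we return to this in the last section.

\section{Preparation}

\subsection{Partitions and bead sets}

We follow \cite{M95} for partitions and symmetric functions. In particular, $\lambda'$ is the conjugate of $\lambda$, and $(\alpha|\beta)$ is Frobenius notation. The content of a node $(i,j)$ is $j-i$, and $c(\lambda)$ is the sum of the contents of the nodes of $\lambda$.

\begin{defn}
Fix $\epsilon\in\{\frac12,1\}$, and let $\Lambda=\bZ+\epsilon$. The \textbf{bead set} of $\lambda$ is
\[ A(\lambda)=\{\lambda_i-i+\epsilon \mid i\geq1\}. \]
Its elements are \textbf{beads}, and the other elements of $\Lambda$ are \textbf{gaps}. The \textbf{radius} of $\lambda$ is the least integer $R\geq0$ such that there is no bead above $R$ and no gap below $-R$. For $A\subset\Lambda$, we write $A^\vee=\{-u\mid u\in\Lambda\setminus A\}$.
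\end{defn}

We use $\epsilon=\frac12$ for matching complexes and $\epsilon=1$ for chessboard complexes. A subset of $\Lambda$ is a bead set exactly when its positive beads and its non-positive gaps are finite and equal in number, and $|\lambda|$ is the sum of the absolute values of all of these. We have $A(\lambda)^\vee=\{\lambda'_i-i+1-\epsilon\mid i\geq1\}$. Given a prime $p$, the residue classes of $\Lambda$ modulo $p$ are called \textbf{runners}. The $p$-core of $\lambda$ is obtained by sliding all beads down their runners, and the number of steps is the weight.

\subsection{Decomposition numbers}

Let $p$ be a prime, with valuation $v$. We write $\chi^\lambda$ for the irreducible characters of the symmetric group $\fS_n$, and $S^\lambda$ for the Specht modules over $\bF_p$. If $\lambda$ is $p$-regular, meaning that it does not have $p$ equal nonzero parts, then $S^\lambda$ has a simple head $D^\lambda$. These are all the simple modules, and they are self-dual and absolutely irreducible. We need the following facts, the last of which is the row removal theorem of \cite{J81}. The others can be found in \cite{JK81}.

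\begin{thm} \label{thm:standard}
Let $\lambda$ be $p$-regular.
\begin{enumerate}
\item Two partitions of $n$ lie in the same block if and only if they have the same $p$-core, or equivalently, the same multiset of contents modulo $p$.
\item $[S^\lambda:D^\lambda]=1$, and if $[S^\mu:D^\lambda]\neq0$ then $\lambda$ dominates $\mu$.
\item A block of weight one consists of partitions $\nu^0,\ldots,\nu^{p-1}$, where $\nu^i$ has a rim $p$-hook of leg length $i$. For $i\leq p-2$, the module $D^{\nu^i}$ occurs once in each of $S^{\nu^i}$ and $S^{\nu^{i+1}}$, and in no other Specht module.
\item If $\mu_1=\lambda_1$, then $[S^\mu:D^\lambda]$ is unchanged when the first row is deleted from both partitions.
\end{enumerate}
\end{thm}

\begin{defn}
Let $L,L'$ be positive integers with $v(L)\neq v(L')$. Suppose $u$ and $u-L-L'$ are beads of $\lambda$, while $u-L$ and $u-L'$ are gaps. Replacing the first two by the last two is a \textbf{$p$-move}, with lengths $L,L'$. We write $\ell(\lambda)$ for the least value of $LL'$ over all $p$-moves of $\lambda$, with $\ell(\lambda)=\infty$ if there are none.
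\end{defn}

A $p$-move preserves the size and the block. It lowers the partition in the dominance order, and it decreases $c$ by
\[ \tfrac12\left(u^2+(u-L-L')^2-(u-L)^2-(u-L')^2\right)=LL'. \]

\begin{thm} \label{thm:JS} (Jantzen-Schaper formula, see \cite{JM97})
There is a filtration $S^\mu=S^\mu(0)\supseteq S^\mu(1)\supseteq\cdots$, such that $S^\mu/S^\mu(1)$ is $D^\mu$ for $p$-regular $\mu$ and zero otherwise, and such that
\[ \sum_{i>0}[S^\mu(i)]=\sum_\nu\pm\left(v(L)-v(L')\right)[S^\nu] \]
in the Grothendieck group. Here, $\nu$ ranges over the partitions that admit a $p$-move to $\mu$, and $L,L'$ are the lengths of that move.
\end{thm}

In the usual statement of this formula, $L$ and $L'$ appear as two hook lengths in one column of $\mu$.

\begin{cor} \label{cor:drop}
If $[S^\mu:D^\lambda]\neq0$ and $\mu\neq\lambda$, then $c(\mu)\leq c(\lambda)-\ell(\lambda)$.
\end{cor}
\begin{proof}
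$D^\lambda$ occurs in $S^\mu(1)$, so it occurs in $S^\nu$ for some $\nu$ that admits a $p$-move to $\mu$. Repeating this, we obtain a nonempty chain of $p$-moves from $\lambda$ to $\mu$. Each move decreases $c$, and the first decreases it by at least $\ell(\lambda)$.
\end{proof}

\section{Hodge theory over the group ring}

\subsection{The Laplacian}

Let $M$ be $M_n$ or $M_{m,n}$, and let $G$ be $\fS_n$ or $\fS_m\times\fS_n$, respectively. Let $C_j=C_j(M)$ be the free abelian group spanned by the oriented matchings $e_1\wedge\cdots\wedge e_j$, for $j\geq0$, with the usual boundary map $\partial$. We grade by the number of edges, so
\[ H_j(C)=\tilde H_{j-1}(M). \]
Declaring the matchings to be orthonormal gives a $G$-invariant, unimodular, positive definite form. Let $\delta$ be the adjoint of $\partial$, and let $\Delta=\partial\delta+\delta\partial$. The three lemmas that follow are essentially contained in \cite{DW02} and \cite{FH98}. We include proofs because we need them in particular coordinates.

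\begin{lem} \label{lem:laplacian}
$\Delta$ acts on the $\chi^\lambda$-isotypic part of $C(M_n)\otimes\bQ$ by the scalar $\theta(\lambda)=c(\lambda)$, and on the $\chi^\lambda\times\chi^\mu$-isotypic part of $C(M_{m,n})\otimes\bQ$ by the scalar
\[ \theta(\lambda,\mu)=c(\lambda)+c(\mu)+\tfrac12\left(m+n-(m-n)^2\right). \]
Characters with $\theta<0$ do not occur in $C$, and the rational homology is isomorphic to the part with $\theta=0$.
\end{lem}
\begin{proof}
Let $\sigma$ be a matching with $j$ edges, to which $h$ different edges can be added. Then $\Delta\sigma=(j+h)\sigma+\sum\sigma'$, where $\sigma'$ is obtained by exchanging a matched vertex with an unmatched one, using a transposition in $G$.

Let $Z$ be the sum of the transpositions in $G$. Those that exchange vertices on two different edges of $\sigma$ cancel in pairs in $Z\sigma$, because exchanging the other two ends gives the same matching with the opposite orientation. For $M_n$, there are $j+\binom{n-2j}2=j+h$ transpositions fixing $\sigma$, so $\Delta=Z$. For $M_{m,n}$, we find
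\[ \Delta-Z=j+(m-j)(n-j)-\tbinom{m-j}2-\tbinom{n-j}2=\tfrac12\left(m+n-(m-n)^2\right). \]
The sum of the transpositions in a symmetric group acts on $\chi^\lambda$ by $c(\lambda)$. The last claims hold because $\Delta$ is positive semidefinite over $\bR$, with kernel isomorphic to the homology.
\end{proof}

\subsection{Multiplicities}

\begin{lem} \label{lem:mult-matching}
Let $S$ be a finite set of non-negative integers, let $x>y\geq0$ be integers not in $S$, and let $\lambda=(S\cup\{x\}\,|\,S\cup\{y\})$ have size $n$. Set
\[ j=y+\sum_{s\in S}s+\#\{s\in S\mid y<s<x\}. \]
Then $\chi^\lambda$ occurs once in $C_j(M_n)$, once in $C_{j+1}(M_n)$, and in no other degree. Furthermore, $\theta(\lambda)=\frac12(x-y)(x+y+1)$.
\end{lem}
\begin{proof}
The Frobenius characteristic of $C_d(M_n)$ is $e_d[h_2]h_{n-2d}$. By Littlewood's identity (\cite{M95}, I.5 and I.8), $e_d[h_2]$ is the sum of $s_\rho$ over the partitions $\rho=(\gamma_1+1,\gamma_2+1,\ldots|\gamma_1,\gamma_2,\ldots)$ with $\sum(\gamma_i+1)=d$. By Pieri's rule, we must count those $\rho$ for which $\lambda/\rho$ is a horizontal strip.

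Write $\lambda=(\alpha_1,\ldots,\alpha_k|\beta_1,\ldots,\beta_k)$ and $\alpha_{k+1}=-1$. Such a $\rho$ has $k$ or $k-1$ diagonal nodes, and in the second case we set $\gamma_k=-1$. The first $k$ columns and the remaining columns impose, respectively, the conditions
\[ \gamma_i\in\{\beta_i-1,\beta_i\},\qquad \alpha_{i+1}\leq\gamma_i<\alpha_i\qquad(1\leq i\leq k). \]
If $\beta_i>x$ or $\beta_i<y$, then $\beta_i=\alpha_i$, which forces $\gamma_i=\beta_i-1$. If $y<\beta_i<x$, then $\beta_i=\alpha_{i+1}$, which forces $\gamma_i=\beta_i$. If $\beta_i=y$, then both values are allowed. This gives the two degrees. The formula for $\theta$ comes from summing contents along diagonal hooks.
\end{proof}

\begin{lem} \label{lem:mult-chess}
Let $\lambda\vdash m$ and $\mu\vdash n$. Take $\epsilon=1$, and write $A=A(\lambda)=\{a_1>a_2>\cdots\}$ and $B=A(\mu)^\vee=\{b_1>b_2>\cdots\}$. Then $\chi^\lambda\times\chi^\mu$ occurs in $C(M_{m,n})$ if and only if, for some $k\geq0$,
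\[ A\setminus B=\{x_0,\ldots,x_k\},\quad B\setminus A=\{y_1,\ldots,y_k\},\quad x_0>y_1>x_1>\cdots>y_k>x_k. \]
In this case, its multiplicity in $C_j$ is $\binom{k}{J-j}$, where $J=n-\#\{i\mid a_i=b_i\}$, and
\[ m-n=\sum x_i-\sum y_i,\qquad \theta(\lambda,\mu)=\sum_{1\leq i\leq l\leq k}(x_{i-1}-y_i)(y_l-x_l). \]
In particular, it occurs in the rational homology exactly when $B=A\setminus\{a_i\}$ for some $i$. Then $a_i=m-n$, and the degree is $n-i+1$.
\end{lem}
\begin{proof}
By the dual Cauchy identity, $C_j$ has characteristic $\sum_{\rho\vdash j}s_\rho h_{m-j}\otimes s_{\rho'}h_{n-j}$. Setting $\gamma_i=\rho_i-i$, Pieri's rule gives the conditions $a_{i+1}\leq\gamma_i<a_i$ and $\gamma_i\in\{b_i-1,b_i\}$. They can be satisfied exactly when $a_{i+1}\leq b_i\leq a_i$ for all $i$, which is the stated interlacing. If $b_i=a_i$ then $\gamma_i=b_i-1$, and if $b_i=a_{i+1}$ then $\gamma_i=b_i$. For the $k$ other indices both values are allowed. Since $|\rho|=n-\#\{i\mid\gamma_i=b_i-1\}$, we obtain the multiplicities.

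For any function $f$ with $f(0)=0$, we have
\[ \sum_i\left(f(a_i)-f(1-i)\right)-\sum_i\left(f(b_i)-f(-i)\right)=\sum f(x_i)-\sum f(y_i). \]
The left side is $m-n$ for $f(u)=u$, and it is $c(\lambda)+c(\mu)+n$ for $f(u)=\binom u2$. Thus $2\theta=\sum x_i^2-\sum y_i^2-(\sum x_i-\sum y_i)^2$, which expands to the stated formula by induction on $k$. We see that $\theta=0$ exactly when $k=0$.
\end{proof}

\subsection{Cancellation and torsion}

The next lemma is the cancellation argument of \cite{B98} Lemma 2.9 and \cite{CU21} section 2.1, applied to a block.

\begin{lem} \label{lem:cancel}
If $\theta$ is prime to $p$ on the characters of a $p$-block of $G$, then the summand of $C\otimes\bZ_p$ in that block is acyclic.
\end{lem}
\begin{proof}
The determinant of $\Delta$ on this summand is a unit, and $\delta\Delta^{-1}$ is a contracting homotopy.
\end{proof}

When $\theta$ is not a unit, we have the following substitute.

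\begin{prop} \label{prop:half}
Let $D$ be a simple $\bF_p[G]$-module. Let $\chi_1,\ldots,\chi_t$ be the irreducible characters that occur in $C$ and whose reductions contain $D$, say with multiplicities $d_1,\ldots,d_t$. Suppose each $\chi_i$ has $\theta(\chi_i)\neq0$, and occurs once in $C_j$, once in $C_{j+1}$, and in no other degree. Then $H_j(C)$ has a direct summand $U^{\dim D}$, where $U$ is a finite abelian $p$-group that is generated by $\sum d_i$ elements and has length $\frac12\sum d_i\,v(\theta(\chi_i))$.
\end{prop}
\begin{proof}
We extend scalars to $\bZ_p$. Let $e\in\bZ_p[G]$ be a primitive idempotent with $eD\neq0$. The complex $eC$ has two nonzero terms $eC_{j+1}$ and $eC_j$, both free of rank $\sum d_i$. On $eC_j$ we have $\partial\delta=\Delta$, so for any choice of bases,
\[ v(\det\partial|_{eC_{j+1}})+v(\det\delta|_{eC_j})=\sum d_i\,v(\theta(\chi_i)). \]
Let $e^*$ be the image of $e$ under the anti-involution $g\mapsto g^{-1}$. The form gives perfect pairings between $eC_i$ and $e^*C_i$, under which $\partial|_{eC_{j+1}}$ is the transpose of $\delta|_{e^*C_j}$. Since $D$ is self-dual, $e^*$ is conjugate to $e$ by a unit of $\bZ_p[G]$, and this unit commutes with $\delta$. The two valuations on the left are therefore equal, and $U=eH_j$ has the stated length.

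Finally, $1$ is a sum of orthogonal primitive idempotents, of which $\dim D$ are conjugate to $e$. Thus $U^{\dim D}$ is a direct summand of $H_j(C)\otimes\bZ_p$, and since it is finite, it is a direct summand of $H_j(C)$.
\end{proof}

\begin{thm} \label{thm:isolated}
Suppose we are in one of the following situations:
\begin{enumerate}
\item $M=M_n$, the partition $\lambda$ is $p$-regular and as in Lemma \ref{lem:mult-matching}, and $\ell(\lambda)>\theta=\theta(\lambda)$.
\item $M=M_{m,n}$, the partitions $\lambda,\mu$ are $p$-regular and as in Lemma \ref{lem:mult-chess} with $k=1$, and both $\ell(\lambda)$ and $\ell(\mu)$ exceed $\theta=\theta(\lambda,\mu)$.
\end{enumerate}
Then $H_j(C)$ has a direct summand $(\bZ/p^{v(\theta)/2}\bZ)^{\dim D^\lambda}$, where $j$ is the lower of the two degrees in which the character occurs.
\end{thm}
\begin{proof}
Let $D$ be $D^\lambda$ or $D^\lambda\boxtimes D^\mu$. By Corollary \ref{cor:drop}, every other irreducible character whose reduction contains $D$ has a negative value of $\theta$, so it does not occur in $C$. We may therefore apply Proposition \ref{prop:half} with $t=d_1=1$.
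\end{proof}

\begin{rem}
For $p=3$ and $\lambda=(5,4,2)$, we have $\theta=9$, $\ell(\lambda)=21$ and $\dim D^\lambda=45$. We obtain a summand $(\bZ/3\bZ)^{45}$ of $\tilde H_3(M_{11})$, which agrees with the computer calculation reported in \cite{SW07}.
\end{rem}

\section{Torsion of odd order}

In this section, $p=2r+1$ is an odd prime. For either value of $\epsilon$, the runners are the sets $p\Lambda+i$ with $|i|\leq r$.

\subsection{Dilation of partitions}

We place a given partition on the runner $p\Lambda$, and fill the other runners to widely separated heights. Such configurations are familiar from the blocks of Rouquier, Chuang and Kessar \cite{CK02}.

\begin{defn}
Let $g$ be a positive integer. Set $k_1=g$, set $k_i=ipg$ for $2\leq i\leq r$, and set $k_{-i}=-k_i$. The \textbf{$g$-dilation} of $\lambda$ is the partition $\hat\lambda$ with bead set $pA(\lambda)\cup F_g$, where
\[ F_g=\bigcup_{0<|i|\leq r}\{u\in p\Lambda+i\mid u<pk_i\}. \]
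\end{defn}

For $u\notin p\Lambda$, exactly one of $u$ and $-u$ lies in $F_g$. Thus the formula does define a bead set, and
\begin{equation} \label{eq:mirror}
A(\hat\lambda)^\vee=pA(\lambda)^\vee\cup F_g.
\end{equation}

\begin{lem} \label{lem:dilate}
Suppose $\lambda$ has radius $R<g$. Then:
\begin{enumerate}
\item $\hat\lambda$ is $p$-regular, and has radius at most $pk_r$.
\item $|\hat\lambda|=p|\lambda|+Q(g)$, where $Q$ is a quadratic polynomial depending only on $p$ and $\epsilon$. Its leading coefficient is positive, and $Q(g)\equiv2g\pmod p$.
\item $\ell(\hat\lambda)\geq\min\{p^2\ell(\lambda),\,p(g-R)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
The bound on the radius is clear. Among any $p$ consecutive beads, one lies on the runner $p\Lambda-r$, and hence below $-pk_r$. There is no gap below this point, so these beads correspond to zero parts. This proves the first claim.

For the second claim, $Q(g)$ is twice the sum of the positive elements of $F_g$. If $u_i$ is the least positive element of $p\Lambda+i$, then $2u_i\equiv2i\pmod p$, and
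\[ Q(g)=\sum_{i=1}^r\left(2u_ik_i+pk_i(k_i-1)\right). \]

For the third claim, consider a $p$-move of $\hat\lambda$. By symmetry, we may assume $p\mid L$. Then $u$ is a bead lying above the gap $u-L$ on the same runner, so $u\in p\Lambda$ and $|u|\leq pR$. If $p\mid L'$, then dividing all positions by $p$ gives a $p$-move of $\lambda$, so $LL'\geq p^2\ell(\lambda)$. Otherwise, the gap $u-L'$ and the bead $u-L-L'$ lie on a runner $p\Lambda+i$ with $i\neq0$, and
\[ u-L-L'<pk_i\leq u-L'<pR. \]
This forces $k_i\leq-g$. Hence $L+L'>p(g-R)$, and $LL'\geq L+L'-1\geq p(g-R)$.
\end{proof}

\subsection{Arbitrary groups of odd order}

\begin{defn}
Let $q$ be an odd positive integer.
\begin{enumerate}
\item For $\epsilon=\frac12$, a partition with bead set $A$ has \textbf{type $q$} if $A\setminus A^\vee=\{\pm\frac{3q}2\}$ and $A^\vee\setminus A=\{\pm\frac q2\}$.
\item For $\epsilon=1$, a pair $(\lambda,\mu)$ has \textbf{type $q$} if $A(\lambda)\setminus A(\mu)^\vee=\{\pm q\}$ and $A(\mu)^\vee\setminus A(\lambda)=\{0\}$.
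\end{enumerate}
\end{defn}

A partition of type $q$ is as in Lemma \ref{lem:mult-matching}, with $x=\frac{3q-1}2$ and $y=\frac{q-1}2$. A pair of type $q$ is as in Lemma \ref{lem:mult-chess}, with $k=1$ and $|\lambda|=|\mu|$. In both cases, $\theta=q^2$. By \eqref{eq:mirror}, dilation takes type $q$ to type $pq$.

\begin{prop} \label{prop:exist}
Fix $k\geq0$. For all sufficiently large $n$, there is a partition of $n$ of type $p^k$, and there is a pair of partitions of $n$ of type $p^k$, such that each partition involved has $\ell>p^{2k}$ and radius $O(\sqrt n)$. If $k\geq1$, they can be chosen $p$-regular. The implied constant depends only on $p$ and $k$.
\end{prop}
\begin{proof}
We use induction on $k$. When $k=0$, the inequality $\ell>1$ always holds. For $t\geq2$ and $d\geq0$, let $S=\{2,3,\ldots,t\}\cup\{t+1+d\}$. The partition $(S\cup\{1\}|S\cup\{0\})$ has type 1 and size $t^2+4t+2+2d$. For pairs, let $\lambda=(t+d,t^{t-1},t-1)$, of size $t^2+t-1+d$. It has beads at $\pm1$ and a gap at 0, so there is a unique $\mu$ such that $(\lambda,\mu)$ has type 1. In either family, every large size can be reached with $d=O(t)$, and then the radii are $O(t)$.

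Suppose the claim holds for $k$ and all sizes $N\geq N_0$. Given a large $n$, take the largest $g$ such that $Q(g)\equiv n\pmod p$ and $Q(g)\leq n-pN_0$. By Lemma \ref{lem:dilate}, such a $g$ exists and has order of magnitude $\sqrt n$. Since $Q(g+p)>n-pN_0$, the integer $N=(n-Q(g))/p$ is at least $N_0$ and is $O(g)$. The examples of size $N$ therefore have radius $R=O(\sqrt g)$, so $p(g-R)>p^{2k+2}$ once $n$ is large. By Lemma \ref{lem:dilate}, their $g$-dilations have all the properties required for $k+1$.
\end{proof}

\begin{thm} \label{thm:main}
Let $T$ be a finite abelian group of odd order. For all sufficiently large $n$, both $\bigoplus_i\tilde H_i(M_n)$ and $\bigoplus_i\tilde H_i(M_{n,n})$ have a direct summand isomorphic to $T$.
\end{thm}
\begin{proof}
By the structure theorem for finitely generated abelian groups, it suffices to show that for each odd prime power $p^k>1$, the number of summands $\bZ/p^k\bZ$ tends to infinity with $n$. By Proposition \ref{prop:exist} and Theorem \ref{thm:isolated}, this number is at least $\dim D^\lambda$, for some $\lambda\vdash n$ with $\lambda_1=O(\sqrt n)$. The trivial and sign modules are labeled by partitions with fewer than $p$ rows, so for large $n$ the module $D^\lambda$ is neither of these. The alternating group then acts faithfully on it, and $p^{(\dim D^\lambda)^2}\geq n!/2$.
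\end{proof}

\section{Explicit results}

\subsection{Jonsson's conjecture}

Here we apply Proposition \ref{prop:half} with two characters.

\begin{thm} \label{thm:jonsson}
Let $p=2r+1$ be an odd prime, and let $\lambda=(p+1,(r+2)^r)$. Then $\tilde H_{r(r+3)/2-1}(M_{r^2+4r+2})$ has a direct summand $(\bZ/p\bZ)^{\dim D^\lambda}$.
\end{thm}
\begin{proof}
We determine all $\nu$ with $[S^\nu:D^\lambda]\neq0$ and $c(\nu)\geq0$. By dominance, $\nu_1\leq p+1$.

Take $\epsilon=\frac12$. The partition $\lambda$ has weight 2, and its $p$-core is the square $(r^r)$, with $c=0$ and bead set $\{\frac12,\ldots,r-\frac12\}\cup\{u\leq-\frac p2\}$. Thus $\nu$ is obtained from the core by two steps $w\mapsto w+p$. Such a step increases $c$ by $pz$, where $z=w+\frac p2$. Among the highest beads on the runners of the core, $r$ are positive, one has $z=0$, and the other $r$ have $z\leq-(r+1)$.

Suppose $\nu_1\leq p$, so all beads of $\nu$ lie below $p$. Then no step takes place on a runner with positive highest bead, and the bead with $z=0$ takes at most one step. If the two steps are on different runners, it follows that $c(\nu)<0$. If they move two beads on one runner, whose highest bead has the value $z\leq0$, then $c(\nu)=p(2z-p)<0$. If they move one bead twice, then $c(\nu)=p(2z+p)\leq-p$. We conclude that $\nu_1=p+1$.

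We may now remove the first row. The rectangle $((r+2)^r)$ has weight 1 and core $((r+1)^{r-1})$, and its rim $p$-hook has leg length $r-1$. The partition in this block with leg length $r$ is $((r+1)^r,1^r)$. By Theorem \ref{thm:standard}, the only possibilities for $\nu$ are $\lambda$ and $\mu=(p+1,(r+1)^r,1^r)$, and each contains $D^\lambda$ once. Both are covered by Lemma \ref{lem:mult-matching}:
\[ \begin{array}{c|c|c|c|c|c}
 & S & x & y & j & \theta\\ \hline
\lambda & \{1,\ldots,r\} & p & 0 & r(r+3)/2 & p(r+1)\\
\mu & \{0,\ldots,r-1\} & p & p-1 & r(r+3)/2 & p
\end{array} \]
The group $U$ in Proposition \ref{prop:half} therefore has length $\frac12(1+1)=1$.
\end{proof}

\subsection{Chessboard complexes at odd primes}

\begin{thm} \label{thm:chess-odd}
Let $p=a+b+1$ be prime, with $a,b\geq1$, and let $N=(a+1)(b+1)$. Then $\tilde H_{N-2}(M_{N+b,N+a})$ has a direct summand $\bZ/p\bZ$.
\end{thm}
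\begin{proof}
The partitions $\lambda=(2b+1,(b+1)^a)$ and $\mu=(2a+1,(a+1)^b)$ are $p$-regular, of sizes $N+b$ and $N+a$. Writing intervals for sets of integers, we have
\[ \begin{aligned}
A(\lambda)&=\{2b+1\}\cup[b-a+1,b]\cup(-\infty,-a-1],\\
A(\mu)^\vee&=[b-a,b]\cup[-2a,-a-1]\cup(-\infty,-2a-2].
\end{aligned} \]
Thus Lemma \ref{lem:mult-chess} applies with $(x_0,y_1,x_1)=(2b+1,b-a,-2a-1)$, and $\theta=p^2$. The elements that have the same index in both sets are those of $[-2a,-a-1]$, so the two degrees are $N-1$ and $N$.

Consider a $p$-move of $\lambda$, with $p\mid L$. The only bead that lies above a gap on its runner is $2b+1$, and this forces $u=2b+1$ and $L=p$. The gap $u-L'$ cannot lie in $[b+1,2b]$, because then $u-L'-p$ would be a gap in $[-a,b-a-1]$. Hence $u-L'<b-a$, which means $L'>p$. We conclude that $\ell(\lambda)>p^2$, and by symmetry $\ell(\mu)>p^2$. The claim now follows from Theorem \ref{thm:isolated}.
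\end{proof}

\subsection{Chessboard complexes at the prime 2}

Let $p=2$. The 2-cores are the staircases $\kappa_s=(s,s-1,\ldots,1)$. We write $C[m,s;n,t]$ for the summand of $C(M_{m,n})\otimes\bZ_2$ in the block with cores $\kappa_s$ and $\kappa_t$, and we use a subscript $(-)_{s,t}$ for projection to such a block. We refer to the first factor of $G$ as the rows, and to the second as the columns.

Call two blocks of consecutive symmetric groups \textbf{adjacent} if a partition in one is obtained from a partition in the other by adding a node. By the branching rule, induction and restriction only connect adjacent blocks.

\begin{lem} \label{lem:parity}
\begin{enumerate}
\item A block of $\fS_k$ is adjacent to at most two blocks of $\fS_{k+1}$, and if there are two, $c$ has opposite parities on them. The same holds for $\fS_{k-1}$. If the given block has core $\kappa_s$ with $s\geq2$, then each adjacent block has core $\kappa_{s-2}$ or $\kappa_{s+2}$.
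\item $\theta$ is even on blocks with cores $(\kappa_s,\kappa_{s-1})$, and odd on blocks with cores $(\kappa_s,\kappa_{s-3})$.
\end{enumerate}
\end{lem}
\begin{proof}
A 2-block of a given symmetric group is determined by the number of nodes of odd content, and this number is congruent to $c$ modulo 2. Adding or removing a node changes it by 0 or 1, and moves one bead to the other runner. This gives the first claim.

Adding a domino to $\lambda$ or to $\mu$ changes the parity of both $c(\lambda)+c(\mu)$ and $\frac12(m+n-(m-n)^2)$, so the parity of $\theta$ depends only on the cores. We compute $\theta(\kappa_s,\kappa_{s-1})=0$ and $\theta(\kappa_s,\kappa_{s-3})=1-4(s-1)^2$.
\end{proof}

For the rest of this subsection, we fix $s\in\{3,4\}$, and set
\[ m=|\kappa_s|+4,\qquad n_w=|\kappa_{s-1}|+2w,\qquad X_w=C[m,s;n_w,s-1]\quad(0\leq w\leq s). \]
Thus $(m,n_s)$ is $(10,9)$ or $(14,14)$. The block of $\fS_m$ with core $\kappa_s$ has five partitions. In decreasing dominance order, they are $\alpha=\kappa_s+(4)$, then $\beta=\kappa_s+(2,2)$, then $(\kappa_s+(2))\cup(1,1)$, and then $\beta'$ and $\alpha'$. Let $D=D^\beta$.

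\begin{lem} \label{lem:D}
$S^\alpha$ is simple, and $\Ext^1_{\bF_2[\fS_m]}(S^\alpha,D)\neq0$. The restriction of $D$ to $\fS_{m-2}$ has no component in the block with core $\kappa_s$.
\end{lem}
\begin{proof}
$S^\alpha=D^\alpha$ because $\alpha$ is the most dominant partition in its block. There is a 2-move from $\alpha$ to $\beta$ with lengths 2 and 4, so Theorem \ref{thm:JS} gives $S^\beta(1)\cong D^\alpha$. Since $S^\beta$ has simple head, it is a non-split extension of these two simple modules. Its dual gives the required class.

In the block of $\fS_{m-2}$ with core $\kappa_s$, both $\chi^\alpha$ and $\chi^\beta$ restrict to a single copy of $\chi^{\kappa_s+(2)}$. The last claim follows from $[D]=[S^\beta]-[S^\alpha]$.
\end{proof}

We write $X[1]$ for the complex with $X[1]_j=X_{j-1}$. We write $\Ext^i(X,D)$ for the group of maps $X\to D[i]$ in the derived category of $\bZ_2[\fS_m]$-modules, forgetting the action on columns.

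\begin{prop} \label{prop:transport}
For $1\leq w\leq s$, the group $\Ext^{i}(X_{w-1},D)$ is isomorphic to a direct summand of $\Ext^{i+1}(X_w,D)$.
\end{prop}
\begin{proof}
Let $\Res$ denote restriction by one step in the columns, and $\Ind$ induction by one step in the rows. As in \cite{B92} and \cite{SW07}, we sort matchings according to the partner of one vertex. For the last column, this gives an exact sequence
\[ E(k,l):\qquad 0\to C(M_{k,l-1})\to\Res C(M_{k,l})\to\Ind C(M_{k-1,l-1})[1]\to0. \]
We tensor with $\bZ_2$, write $n=n_w$, and set
\[ \begin{gathered}
Y=C[m-1,s-2;n-1,s-3],\qquad Y_0=C[m-1,s-2;n-2,s-1],\\
W=C[m-2,s;n-2,s-1].
\end{gathered} \]
There is no block of $\fS_{m-1}$ with core $\kappa_{s+2}$, since that core is too large. Likewise, since $w\leq s$, there is no block of $\fS_{n-1}$ with core $\kappa_{s+1}$. We now project three of the exact sequences to blocks, and use Lemmas \ref{lem:cancel} and \ref{lem:parity} to discard the terms on which $\theta$ is odd.

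First, project $E(m,n)$ to the cores $(\kappa_s,\kappa_{s-3})$. The left term is acyclic. The middle term receives contributions from $X_w$ and from at most one other column block, on which $\theta$ is odd. Thus we have a quasi-isomorphism
\begin{equation} \label{eq:a}
(\Res X_w)_{s,s-3}\simeq(\Ind Y)_{s,s-3}[1].
\end{equation}
Second, project $E(m-1,n-1)$ to $(\kappa_{s-2},\kappa_{s-1})$. The right term receives contributions from $W$ and from at most one other row block, on which $\theta$ is odd. This gives a distinguished triangle
\begin{equation} \label{eq:b}
Y_0\to(\Res Y)_{s-2,s-1}\to(\Ind W)_{s-2,s-1}[1].
\end{equation}
Third, project $E(m,n-1)$ to $(\kappa_s,\kappa_{s-1})$. The middle term comes from $C[m,s;n-1,s-3]$, which is acyclic. Hence
\begin{equation} \label{eq:c}
X_{w-1}\simeq(\Ind Y_0)_{s,s-1}.
\end{equation}

We apply the exact functor $(\Ind-)_{s,s-1}[1]$ to \eqref{eq:b}, and substitute \eqref{eq:a} and \eqref{eq:c}. The result is a distinguished triangle
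\[ X_{w-1}[1]\to X'\to W'[2]. \]
As complexes of $\fS_m$-modules, $X'$ is a direct summand of $X_w$, and $W'$ is a direct summand of the complex induced from $W$. By Frobenius reciprocity and Lemma \ref{lem:D}, $\Ext^*(W',D)=0$. Therefore $\Ext^{i+1}(X',D)\cong\Ext^i(X_{w-1},D)$.
\end{proof}

\begin{thm} \label{thm:two}
There is an element of order 2 in $\tilde H_i(M_{10,9})$ for some $i\leq6$, and in $\tilde H_i(M_{14,14})$ for some $i\leq10$.
\end{thm}
\begin{proof}
By \cite{BLVZ94}, $H_j(C(M_{k,l}))$ vanishes for $j<\min\{k,l,\lfloor(k+l+1)/3\rfloor\}$. Since $(m,n_0)$ is $(10,3)$ or $(14,6)$, the homology of $X_0$ is a lattice $P$ in the top degree $n_0$. We have $A(\kappa_{s-1})^\vee\cup\{m-n_0\}=A(\alpha)$, so by Lemma \ref{lem:mult-chess}, the character of $P$ as an $\fS_m$-module is a nonzero multiple of $\chi^\alpha$. Because $S^\alpha$ is absolutely simple, $\bZ_2[\fS_m]$ acts on $P$ through a full matrix ring, and $P/2P$ is a direct sum of copies of $S^\alpha$. By Lemma \ref{lem:D},
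\[ \Ext^{n_0+1}(X_0,D)\cong\Ext^1_{\bF_2[\fS_m]}(P/2P,D)\neq0. \]
Proposition \ref{prop:transport} gives $\Ext^{n_0+s+1}(X_s,D)\neq0$. Hence $H_j(X_s)\neq0$ for some $j\leq n_0+s+1$.

It remains to show that this group is finite. By Lemma \ref{lem:mult-chess}, a row partition $\lambda$ contributes rational homology to $X_s$ only in a degree $n_s-i+1$ for which $\lambda_i-i+1=m-n_s=4-s$. All five partitions in our block have $\lambda_s\leq2$, so this forces $i\leq s-1$. The rational homology therefore lies in degrees at least $n_s-s+2=n_0+s+2$. Finally, $n_0+s+1$ is 7 for $s=3$ and 11 for $s=4$.
\end{proof}

\subsection{Determinantal ideals}

\begin{cor} \label{cor:betti}
Let $p$ be a prime. Suppose $N\geq14$ if $p=2$, and $N\geq(p^2+4p-1)/4$ if $p$ is odd. Then the ideal of $2\times2$ minors of a generic $N\times N$ matrix has a strictly larger sum of Betti numbers in characteristic $p$ than in characteristic 0. For odd $p$, the same holds for all sufficiently large generic symmetric matrices.\end{cor}
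\begin{proof}
We use the identification in \cite{RR00}. Let $V$ and $V'$ be free abelian groups of rank $N$. The quotient by the ideal is the Segre ring $B=\bigoplus_d\Sym^dV\otimes\Sym^dV'$. Its Betti numbers over a field $K$ are the dimensions of the homology of the Koszul complex $\bigwedge^*(V\otimes V')\otimes B\otimes K$. For $n\leq N$, the part of the integral Koszul complex with weight $(1^n;1^n)$ is $C(M_{n,n})$. By the universal coefficient theorem, the homology in each weight is at least as large in characteristic $p$ as in characteristic 0, and is larger if there is $p$-torsion. This torsion is provided by Theorem \ref{thm:two}, or by Theorem \ref{thm:chess-odd} with $a=b$.

For symmetric matrices, the Koszul complex is $\bigwedge^*(\Sym^2V)\otimes\bigoplus_d\Sym^{2d}V$. For even $n\leq N$, its part of weight $(1^n)$ is $C(M_n)$, and we apply Theorem \ref{thm:main}.
\end{proof}

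\section{Open problems}

\begin{enumerate}
\item Does any matching complex have 2-torsion in its homology? Dilation needs a runner that is preserved by negation, and there is none when $p=2$ and $\epsilon=\frac12$. The proof of Theorem \ref{thm:two} depends on moving the row and column blocks separately.
\item Is the exponent of the 2-torsion of chessboard complexes unbounded?
\item What is the least $n$ for which $M_n$ has $p$-torsion? Theorem \ref{thm:jonsson} gives the upper bound $(p^2+6p+1)/4$. For chessboard complexes, Theorem \ref{thm:chess-odd} with $a=1$ gives $p$-torsion for $M_{3p-4,2p-1}$, whose sides are only linear in $p$.
\item Does the group in Theorem \ref{thm:jonsson} have an element of order $2r+1$ when $2r+1$ is composite? Theorem \ref{thm:main} produces all odd prime powers, but in much larger complexes.
\item Do the Betti numbers of ideals of $t\times t$ minors change in every positive characteristic when $t>2$? The relevant lattices have no evident unimodular form, so Proposition \ref{prop:half} would need a correction term.
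\end{enumerate}

\end{document}
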